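# Feasibility of Sporadic Real-Time Tasks on Two Processors Is PSPACE-Complete, in Dense and in Discrete Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A system of sporadic tasks is feasible on $m$ processors if every legal pattern of job releases can be scheduled without missing a deadline. On one processor, deciding feasibility is coNP-complete. On several processors the complexity has remained open between coNP-hardness and a doubly exponential algorithm for integer release times. We show that the problem is PSPACE-complete for every fixed $m\ge 2$, and also when $m$ is part of the input. For the upper bound we use a representation resembling circle-configurations, which were introduced for the analysis of distance-bounding protocols. The overload of a pattern with real release times is an average, taken around the unit circle, of the overloads of integer patterns. These can be searched using truncated time differences alone. The upper bound covers arbitrary deadlines. For the lower bound we store a computation in the idle gaps between the ticks of a periodic task. It needs only two processors and constrained deadlines.

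## 1. Introduction

Much real-time software is modelled as a set of *sporadic tasks*. A task $(C,D,T)$ releases jobs at unpredictable moments, at least $T$ time units apart. Each job needs $C$ units of processing within $D$ units of its release. Jobs run on $m$ identical processors, and may be preempted and migrated. The *feasibility problem* asks whether all deadlines can be met, however the jobs are released.

For one processor the problem is well understood. It suffices to release all tasks together and to compare demand with supply on a single interval [3], and the problem is coNP-complete [10, 11]. For two or more processors there is no such simple worst case, and Baruah and Pruhs included multiprocessor feasibility among the open problems of real-time scheduling [4]. Bonifaci and Marchetti-Spaccamela [5] gave the first algorithm. It takes doubly exponential time, and assumes integer release times and *constrained deadlines*, that is, $D\le T$. They left open where the problem lies between coNP and 2EXPTIME. To the best of our knowledge, neither bound has been improved for this model.

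There are two obstacles to an efficient algorithm. A job may be released between two clock ticks, so there is a continuum of patterns. Moreover, a pattern has many schedules, and the algorithm of [5] tracks the set of all backlogs that they can produce.

The first obstacle also arises for distance-bounding protocols. Kanovich, Ban Kirigin, Nigam, Scedrov and Talcott [17] handle it with *circle-configurations*, which split a timed state into two parts. Fractional parts are arranged on a unit circle, and integer parts are kept as truncated differences. We apply a similar split to a numerical certificate of infeasibility, the *excess* of a pattern. The excess depends linearly on the arcs of the circle, so the circle can be averaged away. The truncated differences that remain take polynomial space, and no schedule has to be stored.

Surprisingly, this bound is tight already for two processors. The excess grows whenever only one job is available and a processor is forced to idle. We build a task system in which such idle gaps can occur only between the ticks of a periodic task, and the position of each gap encodes a state of a computation. The system is overloaded exactly when the computation is long enough.

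Section 2 gives two examples. Section 3 defines the model and the excess. Section 4 develops the circle argument and shows that dense and discrete time give the same feasibility problem. Section 5 states the complexity results and proves the upper bound, and Section 6 proves the lower bound. Section 7 discusses related and future work.

## 2. Motivating Examples

### 2.1. An Idle Gap Between Ticks

Take two processors and the tasks $\tau_1=\tau_2=(1,1,2)$ and $\tau_3=(2,3,3)$. No interval contains the releases and deadlines of more work than twice its length, so the natural extension of the uniprocessor test accepts the system.

Now release $\tau_1$ and $\tau_2$ at times $0$ and $2$, and $\tau_3$ at time $0$. Six units of work are due by time $3$. During $[1,2)$ only $\tau_3$ is available, so at most $2+1+2=5$ units can be done. The work exceeds the usable capacity by $1$, and the cause is the gap between the two "ticks" of $\tau_1$ and $\tau_2$. Our lower bound uses exponentially many such gaps.

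### 2.2. Releases Between Ticks

Postpone all releases of $\tau_2$ and $\tau_3$ by $0.3$. The usable capacity becomes $5.6$, so the excess is $0.4$.

The releases now occupy two points of the unit circle, which cut it into arcs of lengths $0.7$ and $0.3$. Rounding the postponed releases down gives excess $1$, and rounding them up gives excess $-1$. We have $0.4=0.7\cdot 1+0.3\cdot(-1)$. Section 4 proves this identity in general.

## 3. Sporadic Task Systems with Dense Time

**Definition 3.1.** A *task system* is a list of $n$ triples $\tau_i=(C_i,D_i,T_i)$ of positive integers written in binary. A *job* of $\tau_i$ has a real *release time* $r$ and the *window* $[r,r+D_i)$. A *pattern* is a finite set of jobs in which any two releases of $\tau_i$ are at least $T_i$ apart.

A *schedule* on $m$ processors runs at each moment at most $m$ jobs, at most one from each task, and switches finitely often. It must run every job of $\tau_i$ for $C_i$ time units within its window. The system is *feasible* if every pattern has a schedule.

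We do not assume $D_i\le T_i$ unless we say so. Allowing jobs to need less than $C_i$ does not change feasibility. Neither does allowing infinite patterns, by compactness applied to the amounts of work done between consecutive releases and deadlines.

**Definition 3.2.** For a pattern $J$, let $A_J(t)$ be the number of tasks with a window in $J$ that contains $t$. The *excess* of $J$ is
$$\mathrm{ex}(J)=\sum_{\text{jobs of }J} C\;-\;\int_{\mathbb R}\min(m,A_J(t))\,dt .$$

The following criterion comes from Horn's flow construction [16].

**Lemma 3.3.** *A task system is infeasible if and only if some pattern has positive excess.*

*Proof.* At time $t$ at most $\min(m,A_J(t))$ jobs can run, so a pattern with positive excess has no schedule.

Conversely, suppose that no pattern has positive excess, and let $J$ be a pattern. Cut the time line at its releases and deadlines into intervals $E$. Form a network with the following arcs:

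- from the source to each job of $\tau_i$, with capacity $C_i$;
- from each job of $\tau_i$ to a node $(i,E)$, for each $E$ in its window, with infinite capacity;
- from $(i,E)$ to a node $E$, with capacity $|E|$;
- from $E$ to the sink, with capacity $m|E|$.

Consider a finite cut, and let $J'$ be the set of jobs on its source side. The cut pays for each job outside $J'$. For each $E$ it also pays at least $|E|\min(m,A_{J'})$, where $A_{J'}$ is evaluated on $E$. Since $J'$ is a pattern, $\mathrm{ex}(J')\le0$. So the capacity of the cut is at least the total work of $J$, and some flow saturates all source arcs.

In each $E$, this flow assigns at most $|E|$ work to each task and at most $m|E|$ work in total. Fill the processors one after another, wrapping around at the end of $E$ [18]. This gives a schedule. ∎

If all releases are integers, we may take the intervals $E$ to be unit slots and the flow to be integral. The schedule then switches only at integer times.

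## 4. The Circle Argument for Release Patterns

We treat the fractional and the integer parts of time separately.

### 4.1. The Unit Circle

Place the releases of a pattern $J$ on a circle of length one, according to their fractional parts. Each deadline falls on the same point as its release. For $\theta\in[0,1)$, let $J_\theta$ be obtained by replacing every release $r$ with $\lfloor r+\theta\rfloor$. In other words, we cut the circle at $1-\theta$, round down on one side of the cut and round up on the other.

The map $r\mapsto\lfloor r+\theta\rfloor$ is monotone and commutes with adding integers. Hence $J_\theta$ is again a pattern.

**Lemma 4.1.** $\mathrm{ex}(J)=\int_0^1\mathrm{ex}(J_\theta)\,d\theta$.

*Proof.* For an integer $u$, the slot $[u,u+1)$ lies in the rounded window of a job if and only if $r<u+1-\theta\le r+D$. So, for all but finitely many $\theta$, the function $A_{J_\theta}$ takes the value $A_J(u+1-\theta)$ on this slot, for every $u$. Therefore
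$$\int_0^1\!\!\int_{\mathbb R}\min(m,A_{J_\theta}(t))\,dt\,d\theta=\sum_{u\in\mathbb Z}\int_0^1\min(m,A_J(u+1-\theta))\,d\theta=\int_{\mathbb R}\min(m,A_J(t))\,dt .$$
Rounding does not change the total work. ∎

**Theorem 4.2.** *The following are equivalent:*

1. *The system is feasible.*
2. *Every pattern with integer releases has a schedule that switches only at integer times.*
3. *No pattern with integer releases has positive excess.*

*Proof.* By the remark after Lemma 3.3, (1) implies (2), and clearly (2) implies (3). If (3) holds, then Lemma 4.1 shows that no pattern has positive excess, so Lemma 3.3 gives (1). ∎

### 4.2. Truncated Time Differences

Let $M$ be the largest of all $D_i$ and $T_i$. A *configuration* is a vector $a\in\{1,\dots,M\}^n$. Its entry $a_i$ is the time since the last release of $\tau_i$, truncated at $M$. The *idle* configuration is $(M,\dots,M)$.

One time slot is described by the following *step*:

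1. Choose a set $X$ of tasks with $a_i\ge T_i$, and set $a_i:=0$ for $i\in X$.
2. Give the step the weight $\sum_{i\in X}C_i-\min(m,|\{i:a_i<D_i\}|)$.
3. Replace each $a_i$ with $\min(a_i+1,M)$.

**Lemma 4.3.** *The system is infeasible if and only if the graph of steps has a simple cycle of positive weight that is reachable from the idle configuration.*

*Proof.* A task has an open window exactly when its latest window is open. Hence closed walks at the idle configuration describe exactly the integer patterns, up to translation, and the weight of a walk is the excess of its pattern.

A closed walk of positive weight decomposes into simple cycles, one of which is positive. Conversely, we can walk to a positive cycle, repeat it many times, and return to the idle configuration in $M$ steps without releases. Now apply Theorem 4.2. ∎

## 5. Complexity Results

**Theorem 5.1.** *Feasibility is in PSPACE, for arbitrary deadlines and with $m$ part of the input. Every infeasible system has an unschedulable integer pattern of singly exponential duration.*

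*Proof.* There are $V=M^n$ configurations. Guess, step by step, a walk of length at most $V$ from the idle configuration. Then guess a cycle of length at most $V$ at its endpoint, and check that its weight is positive. We store two configurations, a step counter, and a weight of absolute value at most $V(n+\sum_i C_i)$. This takes polynomial space. The first claim follows from Lemma 4.3 and Savitch's theorem [20].

Every step has weight at least $-n$. So $n(V+M)+1$ repetitions of the cycle suffice in the proof of Lemma 4.3, which gives the second claim. ∎

**Theorem 5.2.** *Feasibility of task systems with $C_i\le D_i\le T_i$ on two processors is PSPACE-hard.*

**Corollary 5.3.** *For each fixed $m\ge2$, and for $m$ given in the input, feasibility is PSPACE-complete. This holds for constrained and for arbitrary deadlines, and in dense and in discrete time.*

*Proof.* Add $m-2$ tasks $(1,1,1)$ to a two-processor instance. Each of them can be served by one processor of its own, and each can keep one processor permanently busy. So the new system is feasible on $m$ processors exactly when the old one is feasible on two. The rest follows from Theorems 4.2, 5.1 and 5.2. ∎

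In particular, unless NP = PSPACE, neither feasibility nor infeasibility on two processors has short, efficiently checkable certificates. Under the same assumption, no exact test can work by building one integer linear program in polynomial time and checking whether it has a solution.

## 6. Proof of Theorem 5.2

We first introduce a convenient PSPACE-hard problem. We then construct the task system and prove the two directions of the reduction.

### 6.1. Long Ascents

An instance of *Long Ascent* consists of an integer $N$ with $1\le N\le2^p$ and two Boolean circuits on *states* $s\in\{0,1\}^p$. One circuit says whether $s$ is *valid*, and the other computes a *height* $h(s)\in\mathbb N$. The all-zero state $0$ is valid and has height $0$.

We order states by height, breaking ties by their value as binary numbers. An *ascent* of length $r$ is a strictly increasing sequence $0=s_0,s_1,\dots,s_r$ of valid states in which consecutive states differ in exactly one bit. The question is whether there is an ascent of length $N$.

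**Lemma 6.1.** *Long Ascent is PSPACE-hard.*

*Proof.* Given a circuit $f:\{0,1\}^a\to\{0,1\}^a$, it is PSPACE-hard to decide whether the orbit of $0^a$ avoids $1^a$. Indeed, $f$ can be the step function of a space-bounded machine, with $1^a$ coding rejection.

Let $\ell=2a+10$ and $w=a+\ell+1$. A *register* has $w$ bits. It holds a string $x\in\{0,1\}^a$, an $\ell$-bit counter $i$, and a parity bit. Let $F$ map $(x,i,\cdot)$ to the register of even weight that holds $f(x)$ and $i+1$. It is undefined if $x=1^a$ or $i=2^\ell-1$.

A state consists of two registers $u,v$ and a phase $g\in\{0,1,2,3\}$, coded as $00,01,11,10$. Thus $p=2w+2$. The *leader* is $u$ in phases $3$ and $0$, and $v$ in phases $1$ and $2$. A state is valid if its leader has even weight and, in addition, $v=F(u)$ in phase $1$ and $u=F(v)$ in phase $3$.

If the leader has counter $i$, the *stage* is $2i$ in even phases and $2i-1$ in odd phases. In even phases, the *agreement* is the number of bits in which the other register agrees with $F(\text{leader})$. It is $0$ in odd phases and when $F(\text{leader})$ is undefined. For valid $s\ne0$, put
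$$h(s)=(w+1)\cdot\text{stage}+\text{agreement}.$$
All other states have height $0$. Finally, let $N=2^\ell-1$.

Suppose that the orbit avoids $1^a$. Starting from $0$, correct the other register bit by bit until it equals $F(\text{leader})$, then advance the phase twice, and repeat. Every step increases the height, and the counter reaches $N$. So there is an ascent of length at least $N$, and its prefix of length $N$ is an ascent too.

Suppose that the orbit reaches $1^a$, which it then does in fewer than $2^a$ steps. In an ascent, no step flips a bit of the leader, because of the parity condition. No step moves the phase backwards modulo $4$, because that lowers the stage. A forward move either keeps the leader or replaces it by its image under $F$. So the leader is always $F^i(0)$ for some $i<2^a$, and all heights are below $2^{a+1}(w+1)$.

A step that preserves the height changes a $0$ into a $1$, so at most $p+1$ states of the ascent share a height. The ascent therefore has at most $2^{a+1}(3a+12)(6a+25)<2^\ell$ states. Its length is less than $N$. ∎

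**Lemma 6.2.** *From an instance of Long Ascent one can compute, in polynomial time, homogeneous linear equations with integer coefficients in variables $z_1,\dots,z_d$ such that:*

1. *The 0/1 solutions are in bijection with the valid states. The solution $z(s)$ starts with the bits of $h(s)$, followed by the bits of $s$, and $z(0)=0$.*
2. *On 0/1 vectors, every left-hand side has absolute value at most $3$.*

*Proof.* Compute the bits of $h(s)$, and a bit meaning "$s$ is invalid", with AND gates, XOR gates and the constant $1$. All these outputs vanish at $s=0$. We may therefore replace the constant $1$ by the OR of the input bits, which needs only AND and XOR.

For a gate with inputs $z_i,z_j$, add two variables $z',z''$ and the equation $z_i+z_j-2z'-z''=0$. This forces $z'$ to be the AND and $z''$ to be the XOR of the inputs. Further equations copy the height to the leading variables and set the invalidity bit to zero. ∎

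Note that the order of valid states is the lexicographic order of their vectors $z(s)$.

### 6.2. The Task System

Fix an instance and its equations, and put
$$k=64(d+1),\qquad Q=2^{p+1},\qquad R=2k^{d+1}Q .$$

We use a family of linear forms $\lambda(z)=\sum_{j=1}^d\lambda_jz_j$. It contains the left-hand side of each equation, and the form $2z_j$ for each of the $p$ variables that hold the state. For each form let $\lambda_0=-(\lambda_1+\dots+\lambda_d)$, and define
$$\theta_j=\frac{\lambda_j\bmod 4}{4}\quad(0\le j\le d),\qquad \alpha_\lambda=1+\sum_{j=0}^d\theta_jk^{j-d}\in[1,2).$$
Let $q$ be $d+1$ plus the number of forms. The number $4k^d\alpha_\lambda$ is an integer. Define
$$U=1000\,qR\prod_\lambda 4k^d\alpha_\lambda,\qquad c_j=k^{d-j}U,\qquad B=k^{d+1}U,\qquad \Lambda=\sum_{j=0}^dc_j .$$

The *frame* is the interval $[y_-,y_+)$ with $y_-=\Lambda+Q-B$ and $y_+=B$. Its length is $H=2B-\Lambda-Q\ge B$.

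For $b=(b_0,\dots,b_d)\in\{0,1\}^{d+1}$, the *slot* of $b$ is $[\mathrm{pos}(b),\mathrm{pos}(b)+Q)$, where $\mathrm{pos}(b)=\sum_j b_jc_j$. This slot *represents* the vector $z$ given by $z_j=b_j\oplus b_0$. Each $z$ is represented twice. As time passes, the slots with $b_0=0$ list all vectors in increasing order, and then the slots with $b_0=1$ list them in decreasing order.

The system has the following *short* tasks.

| Tasks | Separation $T$ | Work $C$ |
|---|---|---|
| three *tick* tasks | $U$ | $(U-Q)/2$ |
| a *digit* task for each $j=0,\dots,d$ | $kc_j$ | $R$ |
| an *equation* task for each equation $\lambda(z)=0$ | $U/\alpha_\lambda$ | $R$ |
| a *bit* task for each form $\lambda=2z_j$ | $U/\alpha_\lambda$ | $2(Q-1)$ |

In every case $T$ is an integer that divides $B$, and $T>U/2$. The deadline of a short task is defined by
$$O=(\Lambda\bmod T)+Q,\qquad D=T-O .$$
Then $\kappa=(H+O)/T$ is an integer, and
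$$y_-\equiv O \pmod T. \tag{1}$$

The *nominal* releases of the task are $y_-+iT$ for $0\le i<\kappa$. The first nominal window starts at $y_-$ and the last ends at $y_+$. By (1), these windows leave uncovered exactly the times of the frame that lie in $[0,O)$ modulo $T$.

Let $W=\sum\kappa C$, summed over the short tasks. The last task is the *long* task
$$\bigl(\,2H-W-(2Q+2N-1),\ H,\ 3H\,\bigr).$$

**Lemma 6.3.** *Let $T=U/\alpha_\lambda$. There is $\varepsilon\in[0,\frac1{32}]$ such that $O=\varepsilon T+Q$ and the following holds. If the slot of $b$ represents $z$, then*
$$\mathrm{pos}(b)/T\equiv\pm\lambda(z)/4+e\pmod 1\qquad\text{for some }e\in[0,\varepsilon].$$

*Proof.* Since $4$ divides $k$, we have $c_j/T=k^{d-j}\alpha_\lambda\equiv\theta_j+\varepsilon_j\pmod 1$, where
$$\varepsilon_j=\sum_{i<j}\theta_ik^{i-j}\in\Bigl[0,\frac1{k-1}\Bigr].$$
Put $\varepsilon=\sum_j\varepsilon_j\le\frac1{32}$. As $\sum_j\theta_j$ is an integer, $\Lambda\bmod T=\varepsilon T$. Finally, $b_j-b_0=(1-2b_0)z_j$, so $\sum_j\theta_jb_j\equiv(1-2b_0)\lambda(z)/4$. Take $e=\sum_jb_j\varepsilon_j$. ∎

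We check that the parameters are legal. Call $C/D$ the *density* of a task. Each tick task has $O=Q$ and density $\frac12$. It also has $\kappa Q\le R$.

Call the other $q$ short tasks *light*. Each has $D\ge T/2\ge U/4$ and $C\le R$, so
$$\sum_{\text{light}}C/T\le\sum_{\text{light}}C/D\le\tfrac18 . \tag{2}$$

The tick tasks contribute between $\frac32(H-R)$ and $\frac32H$ to $W$. By (2) and $\kappa T\le2H$, the light tasks contribute at most $H/4$. Since $2N\le Q$, the work of the long task lies between $H/4-3Q>0$ and $H/2+3R/2\le H$. Hence all tasks satisfy $1\le C\le D\le T$. All numbers have polynomially many bits and can be computed in polynomial time.

The construction works as follows. A slot that all short tasks leave uncovered adds $Q$ to the excess. The digit and equation tasks allow this only for slots that represent valid states. Changing one state bit between two uncovered slots costs half a job of a bit task, that is, $Q-1$.

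### 6.3. From an Ascent to an Overload

**Lemma 6.4.** *If there is an ascent of length $N$, the system is infeasible on two processors.*

*Proof.* Select both slots of $z(s_i)$ for every state $s_i$ of the ascent. In time order, these $2N+2$ slots represent $s_0,\dots,s_N,s_N,\dots,s_0$.

Release one long job at $y_-$. Give the tick, digit and equation tasks their nominal releases. Their windows avoid the selected slots. For tick and digit tasks this holds because $\mathrm{pos}(b)\bmod T\le\Lambda\bmod T$. For equation tasks it holds by Lemma 6.3.

Consider the bit task of $z_j$. By Lemma 6.3, a slot representing $z$ lies in $z_jT/2+[0,O)$ modulo $T$. Start with the nominal releases, which avoid the first slot. Go through the selected slots in order. Whenever $z_j$ differs between the current slot and the next one, postpone by $T/2$ all jobs that come after the current slot. This preserves the separation and leaves every selected slot uncovered.

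Let $L_j$ be the number of postponements, which is even. Keep only the first $\kappa-L_j/2$ jobs. Their windows end by $y_+$.

Since $\sum_jL_j=2N$, the short jobs have total work $W-2N(Q-1)$. Together with the long job, the work is $2H-(2N+2)Q+1$. All windows lie in the frame, and only the long job is available in the selected slots. So $\int\min(2,A_J)\le2H-(2N+2)Q$, and the excess is at least $1$. ∎

### 6.4. From an Overload to an Ascent

Now consider an arbitrary pattern, with real release times. For a long job with window $I$, define the following quantities.

- $Y$ is the set of times in $I$ that lie in no short window.
- For each short task, $\nu$ is the number of its windows that meet $I$.
- $\Delta$ is the largest distance by which such a window extends to the left of $I$, plus the largest distance by which one extends to the right. Either term may be zero.
- The *deficit* of a tick task is $\kappa D$ minus the amount of time in $I$ that its windows cover. Let $\xi$ be the least deficit among the three tick tasks.

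Deficits are non-negative, since $H=(\kappa-1)T+D$ and a task covers at most $D$ time units of any interval of length $T$. Put
$$\Phi=|Y|-\tfrac32\xi-\tfrac14\Delta-\sum_{\text{light}}C(\kappa-\nu).$$

**Lemma 6.5.** *If the pattern has positive excess, then $\Phi>2Q+2N-1$ for some long job.*

*Proof.* Windows of the same task are disjoint. So the excess is the integral over $t$ of
$$(\text{total density of the tasks with a window containing }t)-\min(2,A_J(t)).$$

Outside the long windows, this integrand is $0$ if $A_J(t)=0$, at most $\frac12-1$ if $A_J(t)=1$, and at most $\frac32+\frac18-2$ otherwise. Thus it is never positive there, and it is at most $-\frac14$ on the overhangs measured by $\Delta$. Short windows are shorter than $H$, and long windows are at least $2H$ apart. So the overhangs are disjoint from each other and from the long windows.

Inside $I$, the value $\min(2,A_J)$ is $1$ on $Y$ and $2$ elsewhere. The three tick tasks contribute at most $3\kappa C-\frac32\xi$ to the integral over $I$, and a light task contributes at most $\nu C$. Adding the work of the long job, we see that the integral over $I$ and its overhangs is at most $\Phi-(2Q+2N-1)$. One of these integrals must be positive. ∎

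Fix such a long job, and translate time so that $I=[y_-,y_+)$. From now on we consider only short windows that meet $I$. If an interval of length $l$ contains $i$ windows of one short task, then
$$iT\le l+O. \tag{3}$$

**Lemma 6.6.** *We have $\Delta<8R$, and $\nu\le\kappa$ for every short task. Moreover, $\nu=\kappa$ for every digit task, every equation task, and every tick task of deficit $\xi$.*

*Proof.* A tick task of deficit $\xi$ leaves exactly $(\kappa-1)Q+\xi$ time units of $I$ uncovered. Hence $|Y|\le R+\xi$.

By (3), $\nu\le\kappa+\Delta/T$ for every short task. With (2), this gives
$$0<\Phi\le R-\tfrac12\xi-\tfrac18\Delta .$$
So $\xi<2R$ and $\Delta<8R<T$, and therefore $\nu\le\kappa$.

Every term $C(\kappa-\nu)$ is now non-negative, and $0<\Phi\le R-\sum_{\text{light}}C(\kappa-\nu)$. So $\nu=\kappa$ for the digit and equation tasks, which have $C=R$. A tick task with $\nu<\kappa$ has deficit at least $D>2R>\xi$. ∎

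The next lemma measures how far a task has fallen behind its nominal releases. Fix a short task. For $y\in Y$, let $i(y)$ be the number of its windows before $y$, and define the *lag*
$$\chi(y)=\frac{y-y_-+O}{T}-i(y).$$

**Lemma 6.7.** *For $y\le y'$ in $Y$,*
$$\chi(y)\equiv\frac yT\pmod 1,\qquad -\frac\Delta T\le\chi(y)\le\kappa-\nu+\frac{O+\Delta}T,\qquad \chi(y')\ge\chi(y)-\frac OT .$$

*Proof.* The congruence is (1). For the three inequalities, apply (3) to the intervals $[y_--\Delta,y]$, $[y,y_++\Delta]$ and $[y,y']$. They contain $i(y)$, $\nu-i(y)$ and $i(y')-i(y)$ windows, respectively. In the second case use $H+O=\kappa T$. ∎

Fix a tick task of deficit $\xi$. Its $\kappa$ windows are separated by $\kappa-1$ gaps, which lie in $I$ and have length at least $Q$ each. Let $r$ be the number of these gaps that meet $Y$. Choose a point of $Y$ in each of them, and call the chosen points $y_1<\dots<y_r$.

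The task leaves $(\kappa-1)Q+\xi$ time units uncovered, and the other $\kappa-1-r$ gaps are disjoint from $Y$. Hence
$$|Y|\le rQ+\xi. \tag{4}$$

**Lemma 6.8.** *Each $y_i$ is within $9R$ of the start of a slot that represents $z(s_i)$ for a valid state $s_i$. These slots are distinct and occur in the order of the $y_i$.*

*Proof.* Let $y$ be the point chosen in the $g$-th gap, where $1\le g\le\kappa-1$. By Lemma 6.7 for the tick task, $y-t\in[-\Delta,Q+\Delta]$, where $t=\Lambda-B+gU$. So $|y-t|\le9R$. The number $t$ is a multiple of $U$, lies strictly between $\Lambda-B$ and $B$, and increases with $g$.

Next apply Lemma 6.7 to a digit task, for which $\nu=\kappa$. It shows that, modulo $T$, the number $t$ lies in $[-17R,(\Lambda\bmod T)+18R]$. The numbers $t$, $T$ and $\Lambda$ are multiples of $U>18R$. Hence
$$t\bmod kc_j\le\Lambda\bmod kc_j<2c_j\qquad(0\le j\le d).$$
The case $j=0$ gives $0\le t\le\Lambda$. The inequalities then say that all base-$k$ digits of $t/U$ are $0$ or $1$. So $t=\mathrm{pos}(b)$ for some $b$. Let $z$ be the vector that its slot represents.

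For every equation or bit task, Lemma 6.3 and $T>500R$ give
$$\frac yT\equiv\pm\frac{\lambda(z)}4+e\pmod 1\ \text{ with }|e|\le\frac1{16},\qquad \frac OT\le\frac1{16},\qquad\frac\Delta T\le\frac1{32}. \tag{5}$$
For an equation task $\nu=\kappa$, so $|\chi(y)|\le\frac3{32}$. Thus $\lambda(z)/4$ is within $\frac5{32}<\frac14$ of an integer. Since $\lambda(z)$ is an integer of absolute value at most $3$, it is zero. So $z$ satisfies all the equations. ∎

Let $L$ be the total number of bit changes along the closed walk $0,s_1,\dots,s_r,0$.

**Lemma 6.9.** $\Phi\le rQ-(Q-1)L$.

*Proof.* Consider the bit task of $z_j$, and let $L_j$ be the number of changes of this bit along the walk. Let $\hat\chi_i$ be the multiple of $\frac12$ nearest to $\chi(y_i)$. By (5), it differs from $\chi(y_i)$ by at most $\frac1{16}$, and it is an integer exactly when this bit of $s_i$ is $0$.

Lemma 6.7 and (5) give
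$$-\tfrac3{32}\le\hat\chi_i\le\kappa-\nu+\tfrac5{32},\qquad \hat\chi_{i+1}\ge\hat\chi_i-\tfrac3{16}.$$
The terms of the sequence $0,\hat\chi_1,\dots,\hat\chi_r,\kappa-\nu$ are multiples of $\frac12$, so this sequence is non-decreasing. It rises by at least $\frac12$ at each change of the bit. Hence $\kappa-\nu\ge L_j/2$, and $C(\kappa-\nu)\ge(Q-1)L_j$.

Sum over the bit tasks and use (4). ∎

**Proof of Theorem 5.2.** By Lemma 6.4, an ascent of length $N$ makes the system infeasible.

Conversely, suppose that the system is infeasible. Lemma 3.3 and Lemmas 6.5 to 6.9 give valid states $s_1,\dots,s_r$ with
$$rQ-(Q-1)L>2Q+2N-1. \tag{6}$$
By the order of the slots, the sequence consists of a strictly increasing part followed by a strictly decreasing part. Each state has two slots, so $r\le2^{p+1}=Q$.

The closed walk has $r+1$ steps. Only three of them can leave the state unchanged: the first, the last, and the one between the two parts. So $L\ge r-2$.

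If $L\ge r-1$, then the left side of (6) is at most $Q+r-1<2Q$, a contradiction. Hence $L=r-2$. This forces $s_1=s_r=0$, and every step within either part changes exactly one bit. So the first part and the reversed second part are both ascents, and their lengths add up to $r-2$.

Now (6) reads $2Q+r-2>2Q+2N-1$, so $r-2\ge2N$. One of the two ascents has length at least $N$.

Thus the system is infeasible exactly when there is an ascent of length $N$. The theorem follows from Lemma 6.1, since PSPACE is closed under complement. ∎

## 7. Related and Future Work

The closest work is that of Bonifaci and Marchetti-Spaccamela [5]. They decide feasibility with a game whose positions are sets of possible backlogs, and they bound the length of an unschedulable pattern by a double exponential. They also show that integer releases need only integer preemptions. We replace the sets of backlogs by the weight of a single walk, which gives polynomial space and a singly exponential witness. We also allow real releases and arbitrary deadlines.

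PSPACE-hardness was known for problems with richer inputs. Geeraerts, Goossens and Lindström [13] prove it for schedulability when the scheduler is part of the input. Bonifaci and Marchetti-Spaccamela [6] prove it for feasibility of recurrent tasks whose jobs are directed acyclic graphs. In Theorem 5.2 a task is just three numbers, and there are only two processors.

Eisenbrand and Rothvoß [10] and Ekberg and Yi [11] prove the uniprocessor lower bounds. The idea of encoding arithmetic conditions in task periods comes from this line of work. There the conditions concern the length of one interval. A second processor lets one long job join exponentially many intervals, and lets the other tasks carry information from each interval to the next. Simulating computations by single-bit changes is familiar from local search [19] and from connectivity problems for Boolean formulas [14]. Lemma 6.1 is a variant suited to our reduction.

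The circle and the truncated differences resemble those of Kanovich et al. [17], where they preserve reachability in timed multiset rewriting. They are related to the regions of Alur and Dill [1]. The rounding map is the digitization of Henzinger, Manna and Pnueli [15], and linear costs are reduced to integer points in a similar way for weighted timed automata [8]. Remaining execution times are not preserved by such abstractions, which is why we first pass from schedules to the excess. That step rests on Horn's construction [16]. Chen, Megow and Schewior [9] use a similar load criterion for a given set of jobs. Necessary tests and approximate tests for sporadic systems appear in [2, 7].

Two questions remain. Our reduction uses binary numbers, and we do not know whether hardness persists when the parameters are written in unary. Also, a feasible system need not have an online scheduler [12]. Online feasibility with constrained deadlines in discrete time is in EXPTIME [5], and our results do not determine its exact complexity.

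## References

1. R. Alur and D. Dill. A theory of timed automata. *Theoretical Computer Science* 126, 1994.
2. T. Baker and M. Cirinei. A necessary and sometimes sufficient condition for the feasibility of sets of sporadic hard-deadline tasks. *RTSS*, 2006.
3. S. Baruah, A. Mok and L. Rosier. Preemptively scheduling hard-real-time sporadic tasks on one processor. *RTSS*, 1990.
4. S. Baruah and K. Pruhs. Open problems in real-time scheduling. *Journal of Scheduling* 13, 2010.
5. V. Bonifaci and A. Marchetti-Spaccamela. Feasibility analysis of sporadic real-time multiprocessor task systems. *Algorithmica* 63, 2012.
6. V. Bonifaci and A. Marchetti-Spaccamela. Feasibility analysis of recurrent DAG tasks is PSPACE-hard. *Theoretical Computer Science*, 2025.
7. V. Bonifaci, A. Marchetti-Spaccamela and S. Stiller. A constant-approximate feasibility test for multiprocessor real-time scheduling. *Algorithmica* 62, 2012.
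8. P. Bouyer, T. Brihaye, V. Bruyère and J.-F. Raskin. On the optimal reachability problem of weighted timed automata. *Formal Methods in System Design* 31, 2007.
9. L. Chen, N. Megow and K. Schewior. An O(log m)-competitive algorithm for online machine minimization. *SIAM Journal on Computing* 47, 2018.
10. F. Eisenbrand and T. Rothvoß. EDF-schedulability of synchronous periodic task systems is coNP-hard. *SODA*, 2010.
11. P. Ekberg and W. Yi. Uniprocessor feasibility of sporadic tasks with constrained deadlines is strongly coNP-complete. *ECRTS*, 2015.
12. N. Fisher, J. Goossens and S. Baruah. Optimal online multiprocessor scheduling of sporadic real-time tasks is impossible. *Real-Time Systems* 45, 2010.
13. G. Geeraerts, J. Goossens and M. Lindström. Multiprocessor schedulability of arbitrary-deadline sporadic tasks: complexity and antichain algorithm. *Real-Time Systems* 49, 2013.
14. P. Gopalan, P. Kolaitis, E. Maneva and C. Papadimitriou. The connectivity of Boolean satisfiability: computational and structural dichotomies. *SIAM Journal on Computing* 38, 2009.
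15. T. Henzinger, Z. Manna and A. Pnueli. What good are digital clocks? *ICALP*, 1992.
16. W. Horn. Some simple scheduling algorithms. *Naval Research Logistics Quarterly* 21, 1974.
17. M. Kanovich, T. Ban Kirigin, V. Nigam, A. Scedrov and C. Talcott. Time, computational complexity, and probability in the analysis of distance-bounding protocols. *Journal of Computer Security* 25, 2017. arXiv:1702.03504.
18. R. McNaughton. Scheduling with deadlines and loss functions. *Management Science* 6, 1959.
19. C. Papadimitriou, A. Schäffer and M. Yannakakis. On the complexity of local search. *STOC*, 1990.
20. W. Savitch. Relationships between nondeterministic and deterministic tape complexities. *Journal of Computer and System Sciences* 4, 1970.
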